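# An h-Principle for Geometric Field Theories in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study smooth, non-extended functorial field theories in the framework of Ludewig and Stoffel, where bordisms carry an arbitrary local geometric structure. We prove that, for every geometry and in every dimension, a field theory with values in finite-dimensional vector bundles extends uniquely to a homotopy invariant field theory of Haefliger structures. No flexibility of the geometry is assumed, and closed manifolds are included. As a consequence, field theories on contact manifolds are equivalent to topological field theories on almost contact manifolds. On symplectic manifolds, partition functions see only the cohomology class and the almost complex structure, and field theories on hyperbolic manifolds extend to flat connections. For contact 3-manifolds we also show that no partition function detects tightness, even in infinite rank and without any continuity.

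*Key words:* field theory; bordism; h-principle; Haefliger structure; contact structure

## 1 Introduction

Following Segal [23] and Atiyah [1], a $d$-dimensional field theory is a symmetric monoidal functor $Z$ from a category of bordisms to a category of vector spaces. In most examples the bordisms carry a geometric structure, on which $Z$ should depend smoothly. Building on work of Stolz and Teichner [24], Ludewig and Stoffel [18] made this precise for an arbitrary *geometry* $\mathcal G$, that is, a stack on smooth families of $d$-manifolds. An object of their bordism category is a germ of a $\mathcal G$-structure along a closed hypersurface, and there are very many such germs. They determined the field theories in one case: if $d=1$ and the structure is an orientation and a map to a manifold $M$, then field theories are vector bundles with connection on $M$ (see also [3]).

Our goal is to determine what a field theory sees of its geometry, for every $\mathcal G$ and every $d$. Unless another target is named, "field theory" has the meaning of [18, Section 3.7]. Thus it is smooth and takes values in finite-dimensional real or complex vector bundles.

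A $\mathcal G$-structure on $X$ can be given by an atlas of local diffeomorphisms to $\mathcal G$-manifolds, related by isometries. If arbitrary smooth maps are allowed as charts, one obtains a *Haefliger structure*, which has a normal bundle of rank $d$. A *formal $\mathcal G$-structure* is a Haefliger structure together with an isomorphism of $TX$ with its normal bundle. Formal structures form a new geometry $\mathcal G^{\mathrm f}$ containing $\mathcal G$. A field theory for $\mathcal G^{\mathrm f}$ is *homotopy invariant* if its values do not change under concordances of formal structures that are constant near the boundary.

**Theorem 1.1.** *For every geometry $\mathcal G$, in every dimension $d\ge1$, restriction is an equivalence from the groupoid of homotopy invariant field theories with geometry $\mathcal G^{\mathrm f}$ to the groupoid of all field theories with geometry $\mathcal G$.*

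Up to concordance, a formal structure is a lift of the tangent bundle along the map $B\Gamma_{\mathcal G}\to BO(d)$ from Haefliger's classifying space. So every geometric field theory comes from a unique topological field theory, smooth in families, with tangential structure $B\Gamma_{\mathcal G}$. In particular, it assigns numbers to closed manifolds that carry no $\mathcal G$-structure at all.

For the rigid geometries of [24], such as hyperbolic geometry, the extension is a theory of flat connections (Corollary 5.1). For contact and symplectic geometry, enough is known about $B\Gamma_{\mathcal G}$ to give the following results.

**Theorem 1.2.** *The groupoid of field theories on cooriented contact $(2n+1)$-manifolds is equivalent to the groupoid of topological field theories, in the sense of Atiyah, on $(2n+1)$-manifolds with a $U(n)$-structure.*

**Theorem 1.3.** *Let $Z$ be a field theory on symplectic $2n$-manifolds. Let $\omega_0,\omega_1$ be cohomologous symplectic forms on a closed manifold $X$ which are homotopic through nondegenerate $2$-forms. Then $Z(X,\omega_0)=Z(X,\omega_1)$.*

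Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure [4, 6], so no field theory detects tightness. Likewise, there are pairs of forms as in Theorem 1.3 which are not symplectomorphic [20], and no field theory tells them apart. For contact 3-manifolds, the conclusion about partition functions requires neither smoothness nor finite rank.

**Theorem 1.4.** *Let $Z$ be any symmetric monoidal functor from the bordism category of cooriented contact $3$-manifolds to vector spaces, Hilbert spaces or complete bornological vector spaces. For closed $X$, the number $Z(X,\xi)$ depends only on the homotopy class of the almost contact structure underlying $\xi$.*

The paper is organized as follows. Section 2 explains the idea of the proof and compares it with earlier work. Section 3 introduces formal geometries and homotopy invariance. In Section 4 we prove Theorem 1.1, in a version that allows any target (Theorem 4.1). Section 5 treats rigid, contact and symplectic geometry. In Section 6 we turn to targets of infinite rank. There we show that finite rank is exactly the condition under which the extension exists, and we prove Theorem 1.4.

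## 2 Discussion of the results

### 2.1 Germs and collars

A *collar* is a bordism that is diffeomorphic to a cylinder but carries an arbitrary $\mathcal G$-structure. A smooth field theory of finite rank sends collars to isomorphisms, and this is the only property of it that we use. What we prove is that inverting the collars turns the geometric bordism category into a topological one.

For example, let a $\mathcal G$-structure be a local diffeomorphism to $\mathbb R^d$. Then bordisms are immersed domains, and no nonempty closed manifold occurs. Formal structures up to concordance are framings. So inverting the collars between immersed domains produces the whole framed bordism category, closed manifolds included.

The theorem does not say that field theories are independent of the geometry. For oriented Riemannian 1-manifolds, a Haefliger structure is a closed 1-form, and a concordance preserves its integral. A theory that sends an interval of length $\ell$ to a matrix $e^{-\ell H}$ extends by the same formula to negative $\ell$.

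### 2.2 Open versus closed manifolds

By Haefliger's theorem [13, 14], a formal structure on an *open* manifold is concordant to a genuine one. On closed manifolds this is false for most geometries of interest.

A closed manifold is, however, a composite of two bordisms without closed components. We can deform the structure on each piece separately. The two deformations disagree along the common boundary, and the discrepancy is a path of germs. Invertibility of collars gives a parallel transport of state spaces along such paths, which we insert between the two pieces. The parametric h-principle shows that the result does not depend on the choices.

### 2.3 Relation to earlier work

The passage from formal to genuine structures on open manifolds (Proposition 4.6) is Haefliger's argument, based on the theorem of Gromov [12] and Phillips [22]. We only add a parameter space. Laudenbach and Meigniez [17] give another treatment of this step, valid for all geometries. The invertibility lemma is adapted from the one-dimensional case in [18, Section 4.2].

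The closest result is due to Ayala [2]. Extending [8], he identifies the *classifying space* of a geometric cobordism category, and notes that it depends only on a tangential structure. This concerns functors that invert every bordism. We invert only the collars, and so cover non-invertible theories.

For *fully extended* theories, Grady and Pavlov [10, 11] reduce geometric structures to local data, and Kenig and Pavlov [16] develop this into a description of the moduli space. Their bordism categories include isotopies of cuts, and their reduction uses cuts in all codimensions. Here only closed hypersurfaces are available, no isotopies are built in, and the theory is not assumed to extend.

### 2.4 The role of the hypotheses

Neither finite rank nor smoothness can be dropped from Theorem 1.1. The heat operators of quantum mechanics give a Riemannian theory of infinite rank with non-invertible collars. For a discontinuous example with $d\geq2$, assign the ground field to a Riemannian germ if its scalar curvature is nonnegative along the hypersurface, and zero otherwise. Assign $1$ or $0$ to a bordism by the same rule. This functor does not invert collars either.

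The theory must also be defined on all hypersurface germs. Invariants that allow only special cuts, such as the sutured theory of Honda, Kazez and Matić [15], are not covered.

Finally, Theorem 1.1 reduces geometric field theories to topological ones, and we do not classify the latter. As in [18], our targets are ordinary categories. We do not know whether Theorem 1.3 holds in infinite rank.

## 3 Formal geometries and homotopy invariant field theories

### 3.1 Geometric bordism categories

We recall the definitions of [18, Section 3] in the form we need. A *family* $X/S$ is a submersion $X\to S$. A *geometry* $\mathcal G$ is a stack on the site of families with $d$-dimensional fibers and fiberwise open embeddings. An *isometry* is a diffeomorphism over $S$ together with an isomorphism of $\mathcal G$-structures covering it.

**Definition 3.1** (chains). A *cut* of $X/S$ is a smooth function $\rho$, taken up to multiplication by positive functions, whose fiberwise differential is nonzero along $\{\rho=0\}$. We denote a cut by its cooriented zero set $Y$ and call $\{\rho\le0\}$ its *past*. We write $Y\le Y'$ if the past of $Y$ is contained in that of $Y'$.

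A *chain* of length $n$ is a family with cuts $Y_0\le\dots\le Y_n$ whose *core* $K=\{\rho_0\ge0\ge\rho_n\}$ is proper over $S$. A *$\mathcal G$-chain* carries in addition a $\mathcal G$-structure. Isomorphisms are germs along the core of isometries that preserve the cuts.

Chains of length $0$ are called *objects*, and chains of length $1$ are called *bordisms*. The two cuts of a bordism may touch or coincide. If they are disjoint, the bordism is *thick*.

The objects form a symmetric monoidal category $\mathrm{Bord}_{\mathcal G}(S)$. A morphism $Y\to Y'$ is an isomorphism class of bordisms whose ends are identified with $Y$ and $Y'$. Composition is gluing [18, Section 3.6]. An isomorphism of objects gives a morphism whose two cuts coincide.

**Definition 3.2** (field theories). Let $\mathcal V$ be a stack of symmetric monoidal categories on smooth manifolds. A *field theory with geometry $\mathcal G$ and values in $\mathcal V$* is a collection of symmetric monoidal functors $\mathrm{Bord}_{\mathcal G}(S)\to\mathcal V(S)$, coherently compatible with pullback in $S$.

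For the stack $\mathcal V=\mathrm{Vect}$ of finite-dimensional vector bundles, this is the definition of [18, Section 3.7], with the simplicial object of chains replaced by the category it presents.

**Definition 3.3** (collars). A bordism is a *collar* if its underlying chain is isomorphic to $Y\times\mathbb R$ with cuts $r-a$ and $r-b$. Here $Y\to S$ is a proper submersion, $r$ is the coordinate of $\mathbb R$, and $a\le b$ are smooth functions on $Y$.

Identities are collars, and collars are closed under disjoint union and pullback.

### 3.2 Haefliger structures

**Definition 3.4** (Haefliger structures). Let $Q/S$ be a family with fibers of any dimension. A *Haefliger structure* $h$ on $Q/S$ consists of

1. an open cover $\{Q_i\}$ of $Q$;
2. families $N_i/S$ with $\mathcal G$-structure, and smooth maps $f_i\colon Q_i\to N_i$ over $S$;
3. for each $x\in Q_i\cap Q_j$, a germ of an isometry $\gamma_{ij}(x)\colon(N_j,f_j(x))\to(N_i,f_i(x))$.

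Locally in $x$, the germs $\gamma_{ij}(x)$ must be represented by a single isometry $\gamma$ with $f_i=\gamma\circ f_j$, and they must satisfy the cocycle condition. An isomorphism between two Haefliger structures is an extension of both to such a cocycle on the union of their covers.

Haefliger structures glue over open covers, and they pull back along base changes and along *all* smooth maps over $S$. The bundles $f_i^*T(N_i/S)$ glue to the *normal bundle* $\nu_h$, and the derivatives of the $f_i$ glue to a map $dh\colon T(Q/S)\to\nu_h$. If $dh$ is invertible, then the $f_i$ are local diffeomorphisms, and by descent $h$ is the same thing as a $\mathcal G$-structure on $Q/S$.

**Definition 3.5** (formal geometry). A *formal $\mathcal G$-structure* on a $d$-dimensional family $X/S$ is a Haefliger structure $h$ together with a bundle isomorphism $\varphi\colon T(X/S)\to\nu_h$. It is *holonomic* if $\varphi=dh$.

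Formal structures form a geometry $\mathcal G^{\mathrm f}$. We identify $\mathcal G$ with its full substack of holonomic structures. The next lemma is Haefliger's graph construction [13, 14].

**Lemma 3.6** (graph). *Let $h$ be a Haefliger structure on $Q/S$. There are an open neighborhood $P$ of the zero section $z\colon Q\to\nu_h$, a Haefliger structure $H$ on $P/S$ with $dH$ surjective, and an isomorphism $z^*H\cong h$.*

*Proof.* The germ of $Q_i\times_SN_i$ along the graph of $f_i$ is a germ of a submersion onto $Q_i$ with a section. The maps $(x,n)\mapsto(x,\gamma_{ij}(x)n)$ identify these germs over $Q_i\cap Q_j$ and satisfy the cocycle condition. Hence they glue to a germ of a submersion onto $Q$ with a section. Its vertical tangent bundle along the section is $\nu_h$, so a fiberwise exponential map identifies it with a neighborhood of the zero section of $\nu_h$. The projections to the $N_i$ are fiberwise submersions and define $H$. ∎

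### 3.3 Homotopy invariance

**Definition 3.7** (deformations). Let $X/S$ be a chain with core $K$, and let $T=[0,1]^k$. A *deformation* over $T$ is a Haefliger structure $h$, relative to $S$, on a neighborhood of $K\times T$ in $X\times\mathbb R^k$, together with an isomorphism $\varphi\colon\mathrm{pr}^*T(X/S)\to\nu_h$. It restricts to a formal structure for each $t\in T$, and it is *holonomic* if these are. Isomorphisms of deformations cover isomorphisms of the underlying chains that do not depend on $t$.

A *concordance* is a deformation over $[0,1]$ which is identified, near $0$ and near $1$, with the constant deformations of two given formal chains.

A deformation is more special than a family over $S\times T$, because its transition germs $\gamma_{ij}$ do not vary with $t$.

A *deformation of morphisms* is a deformation of a bordism whose ends are identified with given deformations of objects. Such deformations can be composed by gluing. Two morphisms $Y\to Y'$ are *concordant* if they are joined by a concordance whose ends are the constant deformations of $Y$ and $Y'$.

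**Definition 3.8** (homotopy invariance). A functor on $\mathrm{Bord}_{\mathcal G^{\mathrm f}}(S)$ is *homotopy invariant* if it inverts collars and takes equal values on concordant morphisms. A field theory is homotopy invariant if this holds for every $S$.

For theories with values in $\mathrm{Vect}$, the first condition is automatic.

**Lemma 3.9** (invertibility). *For any geometry, a field theory with values in $\mathrm{Vect}$ inverts all collars.*

*Proof.* Invertibility can be checked pointwise, so consider a collar over a point with cuts $r-a$ and $r-b$. Put $a_t=(1-t)a+tb$. For fixed $t\in[0,1]$, the regions between the graphs of $a_t$ and $a_{t+u^2}$ form a smooth family of bordisms, parametrized by small $u$. At $u=0$ this is an identity, so its value is invertible for small $u$. The same holds for the regions between $a_{t-u^2}$ and $a_t$. By compactness of $[0,1]$, the collar is a composite of finitely many bordisms with invertible values. ∎

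Over a point, homotopy invariant functors are topological field theories in the usual sense.

**Proposition 3.10.** *Thick formal bordisms over a point, taken up to concordance, form a symmetric monoidal category $h\mathrm{Bord}(\mathcal G^{\mathrm f})$. Homotopy invariant functors on $\mathrm{Bord}_{\mathcal G^{\mathrm f}}(\mathrm{pt})$ are the same as functors on this category, compatibly with symmetric monoidal structures.*

*Proof.* Let $\sigma=(h,\varphi)$ be a formal structure on $Y\times J$, with $J$ an interval, and let $g\colon\mathbb R\to J$ be any smooth function. Define $g^*\sigma$ by pulling back $h$ along $\mathrm{id}\times g$ and carrying $\varphi$ along by translations of $\mathbb R$. Two functions with the same germs at the ends of an interval are linearly homotopic, so they give concordant bordisms.

For an object $Y$, let $c_Y$ be the collar $Y\times[0,1]$ with structure $g^*\sigma$, where $g(r)=r$ near $0$ and $g(r)=r-1$ near $1$. This is a unit for thick bordisms up to concordance. Indeed, compressing $c_Y$ into a neighborhood of the end of a thick bordism replaces its structure there by one of the form $g^*\sigma$, with $\varphi$ rescaled by a positive function in the $r$-direction. Both changes are undone by linear homotopies. In the same way, a thick collar $Y\times[0,1]$ has an inverse, given by a function $g$ that runs from $1$ to $0$ and has slope one near both ends.

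Hence $W\mapsto W\circ c_Y$ is a homotopy invariant symmetric monoidal functor to $h\mathrm{Bord}(\mathcal G^{\mathrm f})$. Any homotopy invariant functor sends $c_Y$ to an invertible idempotent, that is, to the identity. So it factors uniquely through this one. ∎

**Remark 3.11.** Let $\Gamma_{\mathcal G}$ be the étale groupoid of germs of isometries between open subsets of $\mathbb R^d$ with $\mathcal G$-structure. By [14], Haefliger structures on a manifold up to concordance correspond to homotopy classes of maps to $B\Gamma_{\mathcal G}$, also relative to a boundary. Thus $h\mathrm{Bord}(\mathcal G^{\mathrm f})$ is the ordinary bordism category for the tangential structure $B\Gamma_{\mathcal G}\to BO(d)$.

## 4 Classification of field theories

This section is devoted to the following result. Together with Lemma 3.9, it implies Theorem 1.1.

**Theorem 4.1** (classification). *Let $\mathcal G$ be any geometry and $\mathcal V$ any stack of symmetric monoidal categories. Restriction is an equivalence from homotopy invariant $\mathcal V$-valued field theories with geometry $\mathcal G^{\mathrm f}$ to collar-inverting $\mathcal V$-valued field theories with geometry $\mathcal G$. The same holds for symmetric monoidal functors on the bordism categories over a point.*

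We prove this one stalk at a time. Fix a manifold $S$ and a point $s\in S$. Let $\mathcal B$ and $\mathcal B^{\mathrm f}$ be the colimits of $\mathrm{Bord}_{\mathcal G}(S')$ and $\mathrm{Bord}_{\mathcal G^{\mathrm f}}(S')$ over the open neighborhoods $S'$ of $s$. Until Section 4.4, all families are germs at $s$, and we shrink $S$ without comment. Since cores are proper, a structure on a chain is then a germ along the compact set $K_s$ in the total space $X$.

**Proposition 4.2.** *For every category $\mathcal D$, restriction is an equivalence from homotopy invariant functors $\mathcal B^{\mathrm f}\to\mathcal D$ to collar-inverting functors $\mathcal B\to\mathcal D$.*

### 4.1 Parallel transport

We treat two situations at once.

- **(H)** $Z\colon\mathcal B\to\mathcal D$ inverts collars, and all deformations are required to be holonomic.
- **(F)** $Z\colon\mathcal B^{\mathrm f}\to\mathcal D$ is homotopy invariant, and all deformations are allowed.

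**Lemma 4.3** (constancy). *In both situations, if $W_t$ is a deformation of morphisms with constant ends, then $Z(W_t)$ is locally constant in $t$.*

*Proof.* In (F), restrict the deformation to a path that is stationary near its endpoints. This gives a concordance.

In (H), we show that the morphism $W_t$ itself is locally constant. Let $(f_i,\gamma_{ij})$ be the cocycle of the deformation. Each $f_i$ restricts to a local diffeomorphism on every slice $X\times\{t\}$. So the fibers of the $f_i$ form a foliation of a neighborhood of $K\times T$. Its leaves are transverse to the slices, have complementary dimension, and lie over single points of $S$.

For $t$ near $t_0$, following the leaves gives an open embedding $e_t$ of a neighborhood of the core in the slice at $t$ into the slice at $t_0$. In a chart, $e_t=f_i(\cdot,t_0)^{-1}\circ f_i(\cdot,t)$. This lifts $e_t$ to an isometry, and the lifts for different charts agree because the $\gamma_{ij}$ are locally constant along leaves.

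Near the cuts the deformation is identified with a constant one. There $e_t$ is the identity, and its lift is the given identification. Since $e_t$ is an isotopy that fixes a neighborhood of the cuts, it preserves the core. Thus it is an isomorphism $W_t\cong W_{t_0}$ compatible with the ends. ∎

A *local system* on $T$ with values in $\mathcal D$ is a family of objects with local trivializations whose transition maps are locally constant. A family of morphisms is *flat* if it is locally constant in these trivializations.

**Lemma 4.4** (transport). *In both situations, for every deformation $Y_t$ of objects, the $Z(Y_t)$ form a local system on $T$, with the following properties.*

1. *Constant deformations give constant local systems, and the construction commutes with pullback in $T$.*
2. *For every deformation $W_t$ of morphisms, $Z(W_t)$ is flat.*
3. *Every natural transformation $Z\to Z'$ is flat.*
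4. *In (F), a holonomic deformation gives the same local system for $Z$ and for $Z|_{\mathcal B}$.*

*Proof.* Fix $t_0$, and write the underlying germ as $Y\times\mathbb R$ with cut $r=0$. For small $\varepsilon>0$, choose $\beta\colon\mathbb R\to[0,1]$ equal to $1$ near $0$ and to $0$ near $\pm\varepsilon$. Pull the deformation back along
$$(y,r,t)\longmapsto\bigl(y,\,r,\,t_0+\beta(r)(t-t_0)\bigr).$$
In (H), the derivative of the new Haefliger structure along the slices is invertible at $t=t_0$. Hence it is invertible for $t$ near $t_0$, and we use it as the new $\varphi$. In both situations, the regions $[-\varepsilon,0]$ and $[0,\varepsilon]$ give deformations of collars
$$c_t^-\colon Y^-\to Y_t,\qquad c_t^+\colon Y_t\to Y^+,$$
defined for $t$ near $t_0$, with $Y^\pm$ constant.

Now let $c^-_t$ and $c^+_t$ be *any* deformations of collars of this kind. By Lemma 4.3, the isomorphism $Z(c_t^+)Z(c_t^-)$ is locally constant. Comparing two choices of $c^-$ with one choice of $c^+$, we see that the trivializations $Z(c^-_t)$ have locally constant transition maps. They define the local system, and every $Z(c_t^+)$ is flat for it.

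Properties 1, 3 and 4 follow at once from this description. For property 2, choose $c^-$ for the source of $W_t$ and $c^+$ for its target, and apply Lemma 4.3 to $c_t^+\circ W_t\circ c_t^-$. ∎

A *homotopy* between two concordances is a deformation over $[0,1]^2$. Near two opposite sides it is identified with the pullbacks of these concordances, and near the other two with constant deformations, compatibly at the corners.

Let $\Pi^{\mathrm f}_n$ be the groupoid of formal chains of length $n$ and homotopy classes of concordances, composed by concatenation. An isomorphism of chains gives a morphism of $\Pi_n^{\mathrm f}$. Define $\Pi_n$ in the same way, using only holonomic chains, concordances and homotopies. Deleting a cut gives functors between these groupoids.

Since the square is simply connected, Lemma 4.4 has the following consequence. In (H), the values of $Z$ on objects form a functor $\Pi_0\to\mathcal D$, and its values on bordisms form a natural transformation between the two resulting functors on $\Pi_1$. In (F), the same holds for $\Pi_0^{\mathrm f}$ and $\Pi_1^{\mathrm f}$.

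### 4.2 Open bordisms

Call a chain *open* if $K_s$ contains no connected component of the fiber $X_s$. Objects and collars are open, and deleting a cut from an open chain gives an open chain. We use the following theorem; see also [7, Section 7.2].

**Theorem 4.5** (Gromov [12], Phillips [22]). *Let $U$ be a manifold without compact components. Let $\mathcal F$ be a foliation of a manifold $P$, with normal bundle $\nu$ and projection $q\colon TP\to\nu$. Then $z\mapsto q\circ dz$ is a weak homotopy equivalence from the space of smooth maps $U\to P$ transverse to $\mathcal F$ to the space of fiberwise surjective bundle maps $TU\to\nu$.*

**Proposition 4.6.** *Let $\sigma$ be a deformation of an open chain over $T=[0,1]^k$, holonomic near $\partial T$. Then there is a deformation over $T\times[0,1]$ which agrees with the pullback of $\sigma$ near $T\times\{0\}$ and near $\partial T\times[0,1]$, and which is holonomic near $T\times\{1\}$.*

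*Proof.* Write $\sigma=(h,\varphi)$. We may take $S$ to be a ball and identify a neighborhood of $K_s$ in $X$ with $U\times S$. We take it small enough that $\sigma$ is defined on it for all $t$ near $T$, and holonomic on it for $t$ near $\partial T$. No compact component of $U$ lies in $K_s$, because the chain is open. After deleting a point from each of them, $U$ has no compact components.

Apply Lemma 3.6 to $h$, obtaining $P$, $H$ and $z$. On the fiber $P_s$, the kernel of $dH$ is a foliation of codimension $d$ with normal bundle $\nu_H$. The zero section gives maps $z_t\colon U\to P_s$, and $\varphi$ gives fiberwise isomorphisms $\varphi_t\colon TU\to\nu_H$ covering them. For $t$ near $\partial T$ we have $\varphi_t=dH\circ dz_t$.

By Theorem 4.5 there is a homotopy $(z_{t,u},\varphi_{t,u})$, $u\in[0,1]$, of this family through fiberwise isomorphisms, such that $\varphi_{t,1}=dH\circ dz_{t,1}$ for all $t$. We take it to be stationary for $t$ near $\partial T$ and for $u$ near $0$ and $1$. Invertibility is an open condition, so we may assume that the homotopy is smooth in $(t,u)$ on a relatively compact neighborhood of $K_s$.

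It remains to extend it to the nearby fibers. The vector bundle $\nu_h$ is isomorphic to the pullback of its restriction to the fiber over $s$. So we may regard $P$ as an open subset of $\nu_h|_s\times S$. After shrinking $S$, the maps $z_{t,u}\times\mathrm{id}_S$ take values in $P$ near the core. Let $\tilde h$ be the pullback of $H$ along them. It agrees with $h$ near $T\times\{0\}\cup\partial T\times[0,1]$.

Define a bundle map $\Phi'$ to be $\varphi$ near $T\times\{0\}\cup\partial T\times[0,1]$, and to be the derivative of $\tilde h$ along the slices near $T\times\{1\}$. These prescriptions agree where they overlap, since $\sigma$ is holonomic near $\partial T$. Over $s$, they agree with $\varphi_{t,u}$. Let $\Phi''$ be any smooth extension of $\varphi_{t,u}$ to the nearby fibers. Choose a function $\chi(t,u)$, supported in the domain of $\Phi'$ and equal to $1$ near the boundary of $T\times[0,1]$, and put
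$$\tilde\varphi=\chi\Phi'+(1-\chi)\Phi''.$$
Over $s$ this equals $\varphi_{t,u}$, so it is invertible after shrinking $S$. The pair $(\tilde h,\tilde\varphi)$ is the required deformation. ∎

**Corollary 4.7.** *On the full subgroupoids of open chains, the functor $\Pi_n\to\Pi_n^{\mathrm f}$ is an equivalence.*

*Proof.* Essential surjectivity, fullness and faithfulness are the cases $k=0$, $1$ and $2$ of Proposition 4.6. ∎

Now fix a collar-inverting functor $Z\colon\mathcal B\to\mathcal D$. By Corollary 4.7, the functor $\Pi_0\to\mathcal D$ of Section 4.1 extends to a functor $Z^{\mathrm f}\colon\Pi_0^{\mathrm f}\to\mathcal D$. The natural transformation given by the values of $Z$ on bordisms then extends uniquely to open formal bordisms. For an open formal bordism with cuts $Y_0\le Y_1$, we denote the resulting morphism by
$$[Y_0,Y_1]\colon\ Z^{\mathrm f}(Y_0)\longrightarrow Z^{\mathrm f}(Y_1).$$

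**Lemma 4.8.** *We have $[Y,Y]=\mathrm{id}$, and $[Y_0,Y_1]$ is invertible for collars. For every open formal chain $Y_0\le Y_1\le Y_2$,*
$$[Y_0,Y_2]=[Y_1,Y_2]\,[Y_0,Y_1].\tag{4.1}$$

*Proof.* Each assertion holds for holonomic chains and is preserved by concordances, by naturality. Every open formal chain is concordant to a holonomic one with the same underlying chain. ∎

### 4.3 General bordisms

Let $Y_0\le Y_1$ be an arbitrary formal bordism. Let $B$ be a finite union of disjoint families of closed $d$-balls, embedded in the region $\{\rho_0>0>\rho_1\}$. We write $Y_0+B$ for the cut whose past is the union of $B$ and the past of $Y_0$. Then $Y_0\le Y_0+B\le Y_1$.

The bordism from $Y_0$ to $Y_0+B$ has core $Y_0\sqcup B$, so it is open. Call $B$ *sufficient* if the bordism from $Y_0+B$ to $Y_1$ is open as well. A component of $X_s$ that lies in the core is disjoint from both cuts, so sufficient $B$ exist: we place one ball in each such component. For sufficient $B$, define
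$$[Y_0,Y_1]:=[Y_0+B,\,Y_1]\,[Y_0,\,Y_0+B].\tag{4.2}$$
For open bordisms this agrees with the previous definition, by (4.1).

**Lemma 4.9** (closed components). *The morphism (4.2) does not depend on $B$. It is natural with respect to concordances, and (4.1) holds for all formal chains.*

*Proof.* Suppose that $B\subset B'$ are both sufficient. The chains $Y_0\le Y_0+B\le Y_0+B'$ and $Y_0+B\le Y_0+B'\le Y_1$ are open. By (4.1), both versions of (4.2) equal
$$[Y_0+B',\,Y_1]\,[Y_0+B,\,Y_0+B']\,[Y_0,\,Y_0+B].$$
Any two sufficient choices are connected by such inclusions: shrink their balls until they are all disjoint, and take the union. This proves independence of $B$. A concordance does not move the cuts, so we can use the same $B$ throughout it, and both factors of (4.2) are natural.

Now let $Y_0\le Y_1\le Y_2$ be any chain. Choose sufficient $B_1$ and $B_2$ for its two bordisms such that $B=B_1\cup B_2$ is sufficient for their composite. This is possible because a component of $X_s$ in the total core either lies in one of the two smaller cores or meets $Y_1$. In the latter case it contains points with $\rho_0>0>\rho_1$.

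By definition,
$$[Y_1,Y_2][Y_0,Y_1]=[Y_1+B_2,Y_2]\,[Y_1,Y_1+B_2]\,[Y_0+B_1,Y_1]\,[Y_0,Y_0+B_1].$$
The bordism from $Y_0+B_1$ to $Y_1+B_2$ is open, and both $Y_1$ and $Y_0+B$ are intermediate cuts of it. So (4.1) lets us replace the two middle factors, which gives
$$[Y_1+B_2,Y_2]\,[Y_0+B,Y_1+B_2]\,[Y_0+B_1,Y_0+B]\,[Y_0,Y_0+B_1].$$
The first two factors now come from an open chain, and so do the last two. Hence the product equals $[Y_0+B,Y_2][Y_0,Y_0+B]=[Y_0,Y_2]$. ∎

### 4.4 Proof of the classification theorem

*Proof of Proposition 4.2.* Let $Z\colon\mathcal B\to\mathcal D$ invert collars. A morphism of $\mathcal B^{\mathrm f}$ is a formal bordism together with identifications of its ends. We send it to $[Y_0,Y_1]$, composed with the values of $Z^{\mathrm f}$ on these identifications. By Lemmas 4.8 and 4.9, this is a well-defined functor. It inverts collars, and it agrees with $Z$ on $\mathcal B$ by (4.2). It takes equal values on concordant morphisms, by naturality and because constant concordances of objects act as identities. So restriction is essentially surjective.

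Let $Z,Z'\colon\mathcal B^{\mathrm f}\to\mathcal D$ be homotopy invariant, and let $\eta\colon Z|_{\mathcal B}\to Z'|_{\mathcal B}$ be a natural transformation. By Lemma 4.4, $Z$ and $Z'$ define functors on $\Pi_0^{\mathrm f}$, and $\eta$ is natural on $\Pi_0$. By Corollary 4.7, $\eta$ has a unique extension that is natural on $\Pi_0^{\mathrm f}$. By Lemma 4.4(3), this is the only possible extension to $\mathcal B^{\mathrm f}$.

The extension commutes with the values of $Z$ and $Z'$ on open formal bordisms, since these are concordant to holonomic ones and everything is flat. Every formal bordism is a composite of two open ones. So the extension is a natural transformation on $\mathcal B^{\mathrm f}$, and restriction is fully faithful. ∎

*Proof of Theorem 4.1.* Let $L(S)$ be the localization of $\mathrm{Bord}_{\mathcal G}(S)$ at the collars. Let $L^{\mathrm f}(S)$ be obtained from $\mathrm{Bord}_{\mathcal G^{\mathrm f}}(S)$ by identifying concordant morphisms and inverting collars. Collars and concordances are compatible with disjoint union and pullback. So $L$ and $L^{\mathrm f}$ are prestacks of symmetric monoidal categories. The two kinds of field theory in the statement are the symmetric monoidal morphisms $L\to\mathcal V$ and $L^{\mathrm f}\to\mathcal V$.

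Quotients and localizations of categories commute with filtered colimits. Hence Proposition 4.2 says that the symmetric monoidal morphism $L\to L^{\mathrm f}$ is an equivalence on the stalk at every point of every manifold. It is therefore locally essentially surjective, locally full and locally faithful, and so it becomes an equivalence after stackification. Since $\mathcal V$ is a stack, the first claim follows. The second is the case $S=\mathrm{pt}$ of the equivalence on stalks. ∎

## 5 Examples of geometries

### 5.1 Rigid geometries

Let a Lie group $G$ act on a $d$-manifold $\mathbb M$, and consider the geometry of $(G,\mathbb M)$-structures [18, Section 3.3]. Germs of isometries between charts are germs of smooth maps $S\to G$. So a formal structure on $X/S$ is a triple $(E,u,\varphi)$, where

- $E$ is a family of flat principal $G$-bundles;
- $u$ is a section of $E\times_G\mathbb M$;
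- $\varphi$ is an isomorphism of $T(X/S)$ with the pullback along $u$ of the vertical tangent bundle of $E\times_G\mathbb M\to X$.

The triple is holonomic when $\varphi$ is the covariant derivative of $u$. A flat bundle on $X\times[0,1]$ is pulled back from $X$, so a concordance is a homotopy of $(u,\varphi)$. Theorem 1.1 therefore gives the following.

**Corollary 5.1.** *Field theories on $(G,\mathbb M)$-manifolds are equivalent to field theories on manifolds with triples $(E,u,\varphi)$ that are invariant under homotopies of $(u,\varphi)$ fixed near the cuts.*

For oriented hyperbolic 3-manifolds, $G=PSL_2(\mathbb C)$ and $\mathbb M$ is contractible. A pair $(u,\varphi)$ exists for every flat $SL_2(\mathbb C)$-bundle on every closed oriented 3-manifold, because both rank three bundles involved are trivial. So a field theory defined only on hyperbolic manifolds already determines invariants of all these flat bundles, depending on the homotopy class of $(u,\varphi)$.

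### 5.2 Contact and symplectic geometry

An *almost contact structure* on a vector bundle of rank $2n+1$ is a cooriented hyperplane subbundle with a conformal class of symplectic forms. Up to homotopy, this is a $U(n)$-structure. The normal bundle of a contact Haefliger structure carries one. A symplectic Haefliger structure has a symplectic normal bundle and a class in $H^2(-;\mathbb R)$.

We use the following theorem of McDuff [19], which improves a theorem of Haefliger by one degree; see also [17].

**Theorem 5.2.** *For cooriented contact geometry in dimension $d=2n+1$, the homotopy fiber of $B\Gamma_{\mathcal G}\to BU(n)$ is $d$-connected. For symplectic geometry in dimension $d=2n$, the homotopy fiber of $B\Gamma_{\mathcal G}\to BU(n)\times K(\mathbb R,2)$ is $d$-connected.*

By obstruction theory and Remark 3.11, this has the following meaning. Let $Q$ be a manifold of dimension at most $d+1$, with an almost contact vector bundle of rank $d$. Then every contact Haefliger structure near $\partial Q$ whose normal bundle is identified with this bundle extends over $Q$, together with the identification. The same holds in the symplectic case, given a symplectic vector bundle and a closed 2-form on $Q$ extending the data near $\partial Q$.

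*Proof of Theorem 1.3.* Write $\omega_1-\omega_0=d\lambda$, and choose a function $\beta(t)$ equal to $0$ near $t=0$ and to $1$ near $t=1$. On $Q=X\times[0,1]$, the closed form $\omega_0+d(\beta\lambda)$ agrees with $\omega_0$ and $\omega_1$ near the two ends. The homotopy of nondegenerate forms makes $\mathrm{pr}^*TX$ a symplectic vector bundle on $Q$. By Theorem 5.2, the two symplectic structures are concordant as formal structures. Now apply Theorem 1.1. ∎

In the contact case, smoothness carries no further information.

**Lemma 5.3.** *For contact geometry, restriction to $S=\mathrm{pt}$ is an equivalence from field theories to collar-inverting symmetric monoidal functors from $\mathrm{Bord}_{\mathcal G}(\mathrm{pt})$ to finite-dimensional vector spaces.*

*Proof.* Let $Z_0$ be such a functor. The proof of Lemma 4.4 used only the existence of the collars $c^\pm$ and Lemma 4.3. We check both for arbitrary smooth families over $S$, in place of deformations over $T$.

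Locally in $S$, a family of objects is given by contact forms $\alpha_s$ on a fixed germ $Y\times\mathbb R$. The forms $\alpha_{s_0+\beta(r)(s-s_0)}$ are contact for $s$ near $s_0$, and they give the collars $c^\pm_s$. Lemma 4.3 was applied only to thick bordisms. A family of thick bordisms with constant ends is locally trivial as a family of manifolds, compatibly with the ends. By Gray's stability theorem [9, Section 2.2], whose isotopy is stationary wherever the contact structure is, it is then locally constant as a family of contact bordisms.

So the spaces $Z_0(Y_s)$ form flat vector bundles and the maps $Z_0(W_s)$ are flat, compatibly with pullback and disjoint union. This extends $Z_0$ to a field theory, and natural transformations extend as well. If $Z$ is any field theory, then the trivializations $Z(c_s^-)$ are smooth. Hence $Z$ is canonically isomorphic to the extension of its restriction to a point. ∎

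*Proof of Theorem 1.2.* By Lemma 5.3, Theorem 4.1 and Proposition 3.10, contact field theories are equivalent to symmetric monoidal functors on $h\mathrm{Bord}(\mathcal G^{\mathrm f})$.

Let $h\mathrm{Bord}^{U(n)}$ be the category of germs and thick bordisms with an almost contact structure on the tangent bundle, with bordisms taken up to homotopy fixed near the cuts. This is the usual bordism category of $U(n)$-manifolds. Pulling back the structure of the normal bundle along $\varphi$ gives a symmetric monoidal functor
$$h\mathrm{Bord}(\mathcal G^{\mathrm f})\longrightarrow h\mathrm{Bord}^{U(n)}.$$
We apply Theorem 5.2 three times. Taking $Q$ to be an open neighborhood of a hypersurface shows that this functor is essentially surjective. Taking $Q$ to be a bordism $W$ shows that it is full. Taking $Q=W\times[0,1]$, which has dimension $d+1$, shows that it is faithful. ∎

## 6 Field theories with values in sheaves

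### 6.1 Finite rank and invertibility

Let $\mathcal V$ be an admissible stack of $C^\infty$-modules in the sense of [18, Section 5]. We need only two of its properties: each $\mathcal V(S)$ is additive with kernels, and its dualizable objects are exactly the finite-dimensional vector bundles.

**Theorem 6.1.** *For a $\mathcal V$-valued field theory $Z$ with any geometry $\mathcal G$, the following are equivalent.*

1. *$Z$ takes values in finite-dimensional vector bundles.*
2. *$Z$ inverts collars.*
3. *$Z$ extends to a homotopy invariant field theory with geometry $\mathcal G^{\mathrm f}$.*

*Proof.* Lemma 3.9 shows that 1 implies 2, and Theorem 4.1 shows that 2 and 3 are equivalent. Assume 2, and let $Y$ be an object. The claim is local in $S$, so we may suppose that the structure is defined on $Y\times(-3,3)$.

Let $Y_r$ be the germ at level $r$, and let $\bar Y_r$ be the same germ with the opposite coorientation. The regions $[0,1]$ and $[1,2]$ give morphisms
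$$\mathrm{ev}\colon Z(Y_0)\otimes Z(\bar Y_1)\to\mathbf 1,\qquad \mathrm{coev}\colon\mathbf 1\to Z(\bar Y_1)\otimes Z(Y_2).$$
The value of the collar $[0,2]$ is
$$(\mathrm{ev}\otimes\mathrm{id})\circ(\mathrm{id}\otimes\mathrm{coev}).\tag{6.1}$$
It is invertible, so after composing $\mathrm{coev}$ with its inverse, one snake identity holds. The other snake composite is then an idempotent of $Z(\bar Y_1)$. This idempotent splits, and its image is a dual of $Z(Y_0)$. Hence $Z(Y)$ is a finite-dimensional vector bundle. ∎

### 6.2 Contact 3-manifolds

Let $Z$ be as in Theorem 1.4, where the three targets carry the algebraic, the Hilbert and the completed bornological tensor product. We find enough invertible collars on a single torus, and then use the familiar fact that powers of a Dehn twist satisfy a linear recurrence in finite dimensions. For the facts about convex surfaces and contact surgery used below, see [5, 9].

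On $(\mathbb R/2\pi\mathbb Z)^2\times\mathbb R$, consider the contact form
$$\alpha=\cos y\,dx+\sin y\,dr,$$
and let $\Sigma$ be the germ along $r=0$. This is a convex torus with two dividing curves, parallel to the $x$-axis.

Choose $g\colon\mathbb R\to\mathbb R$ such that $g'$ is a periodic bump function, supported in $(0,\pi)$ modulo $2\pi$, symmetric about $\pi/2$, and of integral $\pm2\pi$ over a period. By symmetry, $-\cot y\cdot g'(y)$ has a periodic primitive $k(y)$. Then
$$\Phi(x,y,r)=\bigl(x+g(y),\ y,\ r+k(y)\bigr)$$
preserves $\alpha$ and commutes with translations in $r$. It induces a Dehn twist along a dividing curve.

For $j\in\mathbb Z$ and $L>\max|jk|$, let $W_j\colon\Sigma\to\Sigma$ be the region between $\{r=0\}$ and $\Phi^j(\{r=L\})$. Its outgoing end is identified with $\Sigma$ by translation and $\Phi^j$.

**Lemma 6.2.** *The morphism $W_j$ does not depend on $L$, and $W_i\circ W_j=W_{i+j}$. The idempotent $Z(W_0)$ has finite rank.*

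*Proof.* Let $\chi(r)$ vanish near $0$ and equal $1$ for $r\ge\delta$, with $\delta>0$ small. The contact vector field with Hamiltonian $\chi(r)\sin y$ vanishes near $r=0$ and equals $\partial_r$ for $r\ge\delta$. Its flow identifies the bordisms for different $L$. The composition rule follows, since gluing adds both the lengths and the exponents.

The collar $W_0$ decomposes into two elbows, so $Z(W_0)$ has the form (6.1). For vector spaces, such an operator has finite rank. For Hilbert spaces it is Hilbert–Schmidt. For complete bornological spaces, $\mathrm{coev}$ is a sum $\sum\lambda_iv_i'\otimes v_i$ with $\lambda\in\ell^1$ and $v_i,v_i'$ bounded. So $Z(W_0)$ takes values in the Banach space spanned by a complete bounded disk, and is nuclear on it. In each case, an idempotent of this kind has finite rank. ∎

Thus $A=Z(W_1)$ is an invertible operator on the finite-dimensional image of $Z(W_0)$, and $Z(W_j)$ acts there as $A^j$.

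*Proof of Theorem 1.4.* We may assume that $X$ is connected. Let $\xi_0,\xi_1$ be homotopic as almost contact structures. After an isotopy they agree on a Darboux ball. Since $\pi_1(S^2)=0$, the homotopy can be taken constant on that ball.

Choose a stabilized Legendrian unknot in the ball, with a standard neighborhood $N$. By Giroux's flexibility theorem, we may assume that the germ along $\partial N$ is $\Sigma$. Then
$$(X,\xi_i)=C_i\circ W_0\circ N,\qquad i=0,1,$$
where $C_i$ is the complement of a slightly larger neighborhood. Put $X_{i,j}=C_i\circ W_j\circ N$.

The solid torus $W_j\circ N$ is tight, because the flow in Lemma 6.2 compresses it into a thickening of $N$. Its meridian differs from that of $N$ by $j$ times the contact longitude. For the appropriate sign of $g$, the manifold $X_{i,j}$ is therefore the result of contact $(1/j)$-surgery on the knot.

By a theorem of Ozbagci [21], contact $(1/j)$-surgery on a stabilized Legendrian knot in the standard $S^3$ is overtwisted for every $j\ge1$. Our surgery takes place in a Darboux ball, so $X_{0,j}$ and $X_{1,j}$ are overtwisted for $j\geq1$. They are also homotopic as almost contact structures. By Eliashberg's classification [6], they are contactomorphic.

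With $v=Z(W_0)Z(N)$ and $u=Z(C_0)-Z(C_1)$, this says that
$$u\bigl(A^jv\bigr)=0\qquad\text{for all }j\ge1.$$
Since $A$ is an invertible operator on a finite-dimensional space, the Cayley–Hamilton theorem expresses the identity as a linear combination of positive powers of $A$. Hence $u(v)=0$, that is, $Z(X,\xi_0)=Z(X,\xi_1)$. ∎
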